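# Dolbeault–Dirac spectral triples on all irreducible quantum flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that the Dolbeault–Dirac operator of every irreducible quantum flag manifold has compact resolvent. The result holds for all $q>0$, $q\neq1$, all covariant Hermitian metrics and all twists by irreducible homogeneous bundles. We find the exact exponential growth rate of the eigenvalues and a Weyl law. In every classical type we prove an exact quantum Parthasarathy formula for suitable metrics. For every spin manifold in the family we construct a real structure satisfying the first-order condition exactly. Finally, we prove that all these spectral triples are compact quantum metric spaces.

## 1. Introduction

Beggs and Majid [BM] ask how to obtain Connes' spectral triples from differential calculi, connections and holomorphic bimodules. Their main example is the standard $q$-sphere. It is the first member of the family of irreducible quantum flag manifolds, which are the $q$-deformations of the irreducible compact Hermitian symmetric spaces.

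Each of these spaces has a canonical Dolbeault complex, due to Heckenberger and Kolb [HK1, HK2]. Krähmer [Kr] constructed Dirac operators with bounded commutators on all of them in 2004, and left open whether the resolvent is compact. Krähmer and Tucker-Simmons [KT] described the Dolbeault–Dirac operator through a Koszul complex and asked for a quantum Parthasarathy formula. Compactness of the resolvent and exponential growth of the eigenvalues are stated as conjectures in [DG, DOW].

### Previously known results

To my knowledge, the best previous results are the following.

* Compact resolvent is known for the $q$-sphere [DS], for quantum projective spaces [DDL, DD, M1, DOS1], and for one space of rank two, the three-dimensional quadric $LG(2,4)$ [M3, DOW].
* On quantum quadrics, the Laplacian on functions has eigenvalues tending to infinity [DG]. On general irreducible quantum flag manifolds, negatively twisted Dolbeault–Dirac operators are Fredholm [DOS2].
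* Formulas of Parthasarathy type are known for projective spaces [DD, M1] and for $LG(2,4)$ [M3]. One natural general version is false [M2].
* Real structures are known for the $q$-sphere [DS, BM] and for odd-dimensional quantum projective spaces [DD].
* The Connes distance is known to give the weak\* topology for the $q$-sphere [AK] and for quantum projective spaces [MK].

### New results

Let $\mathfrak g$ be a complex simple Lie algebra with highest root $\theta$, normalised by $(\theta,\theta)=2$. Let $\alpha_t$ be a simple root with coefficient $1$ in $\theta$. Let $X$ be the corresponding flag manifold, of complex dimension $N$, and let $\deg X$ be its degree in the embedding given by the fundamental weight $\omega_t$.

Fix $q>0$ with $q\ne1$, and put $Q=\max(q,q^{-1})$. Let $B$ be the quantum flag manifold, $L\subset U_q(\mathfrak g)$ the Levi subalgebra, and $W=W_\mu$ a simple $L$-module of highest weight $\mu$.

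Let $(\Omega^\bullet,d)$ be the Dolbeault complex twisted by $W$. We write $d$ for $\bar\partial$. Choose a covariant Hermitian metric in each degree. Let $H=\bigoplus_\lambda H_\lambda$ be the $L^2$-completion with its Peter–Weyl decomposition, let $\gamma$ be the parity of the degree, and put $D=d+d^*$. Section 2 gives the full definitions.

**Theorem A.** *For every $X,q,W$ and all metrics, $(B,H,D,\gamma)$ is an even equivariant spectral triple. There are constants $0<c\le C$ such that, for all but finitely many $\lambda$,*
$$c\,Q^{(\lambda,\theta)/2}\ \le\ |D|\ \le\ C\,Q^{(\lambda,\theta)/2}\qquad\text{on }H_\lambda .$$
*The number $n(x)$ of eigenvalues of $|D|$ in $[0,x]$, with multiplicity, satisfies*
$$n(x)\sim 2^N\dim W\,\Big(\frac{\deg X}{N!}\Big)^2\Big(\frac{\log x}{\log Q}\Big)^{2N}\qquad(x\to\infty).$$
*For trivial $W$ we have $\ker D=\mathbb C1$, so the K-homology class is nonzero.*

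The *degree* of a weight $\nu$ is $\deg\nu=(\nu,\omega_t)$. The *depth* of a simple $\mathfrak g$-module $V$ is the difference between the degrees of its highest and lowest weights. The adjoint module has depth two. A module of depth one exists whenever $\mathfrak g$ is classical: take a spin or half-spin module for quadrics, and the vector module otherwise.

Let $Z_V$ be the central element of $U_q(\mathfrak g)$ which acts on modules of highest weight $\lambda$ by
$$z_V(\lambda)=\sum_\nu \dim V[\nu]\;q^{2(\lambda+\rho,\nu)}.$$
Here $V[\nu]$ is the weight space and $\rho$ is the half-sum of the positive roots.

**Theorem B.** *Let $V$ be simple of depth one. For every $W=W_\mu$ there are metrics for which*
$$D^2=\frac{Z_V-z_V(\mu)}{(q-q^{-1})^2}.$$
*If $\mu$ is dominant for $\mathfrak g$, these metrics are unique up to a common factor.*

For example, take a Grassmannian of $\mathbb C^n$ and trivial $W$, and write $\lambda=(\lambda_1,\dots,\lambda_n)$ with $\sum\lambda_i=0$. Then $D^2$ acts on $H_\lambda$ by
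$$(q-q^{-1})^{-2}\sum_i (q^{2\lambda_i}-1)\,q^{n+1-2i}.$$
In general, as $q\to1$ the eigenvalues tend to a fixed multiple of the classical values $|\lambda+\rho|^2-|\mu+\rho|^2$.

Theorem B does not conflict with [M2], which concerns identities in $U_q(\mathfrak g)\otimes\mathrm{Cl}_q$ modulo Levi terms. Our identity holds on sections, where Levi factors occurring inside $Z_V$ can be moved onto the fibre.

Let $2\rho_{\mathfrak u}$ be the sum of the roots of degree one. The manifold $X$ is spin exactly when $\rho_{\mathfrak u}$ is an integral weight.

**Theorem C.** *Let $X$ be spin, and let $W$ be one-dimensional of weight $-\rho_{\mathfrak u}$. There are metrics and an antiunitary $J$ such that*
$$J^2=(-1)^{N(N+1)/2},\qquad JD=DJ,\qquad J\gamma=(-1)^N\gamma J,$$
$$[a,JbJ^{-1}]=0,\qquad [[D,a],JbJ^{-1}]=0\qquad(a,b\in B).$$
*Thus the spectral triple is real, of KO-dimension $2N$ modulo $8$.*

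**Theorem D.** *For every spectral triple in Theorem A, the Connes distance*
$$\operatorname{dist}(\phi,\psi)=\sup\{|\phi(b)-\psi(b)|:\|[D,b]\|\le1\}$$
*metrizes the weak\* topology on the state space of the C\*-completion $\overline B$. The supremum may be taken over $B$, or over all elements of $\overline B$ with bounded commutator.*

Theorems A and D include types $E_6$ and $E_7$, as does Theorem C. Theorem B does not. We do not claim that the metrics in Theorems B and C coincide.

The proof of Theorem A avoids computing $D^2$. As in the Casselman–Osborne theorem [CO], a central element acts on the Dolbeault complex as a scalar up to homotopy. We show that the homotopy can be chosen of order one less than the central element. This gain of one order is exactly the required lower bound for $|D|$.

## 2. The setting

### 2.1. Standard facts

We use the Hopf $*$-algebra $U=U_q(\mathfrak g)$ with the conventions of [KT]. Its generators are $E_i,F_i$ and $K_\nu$, with $\nu$ in the weight lattice. Writing $K_i=K_{\alpha_i}$, we have
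$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,$$
$$E_i^*=K_iF_i,\qquad S^2(x)=K_{-2\rho}\,x\,K_{2\rho}.$$
Put $q_i=q^{(\alpha_i,\alpha_i)/2}$. The root $\alpha_t$ is long, so $q_t=q$.

The subalgebra $L$ is generated by all $K_\nu$ and by the $E_j,F_j$ with $j\neq t$. Finite-dimensional modules over $U$ or $L$ are always of type 1 with integral weights. They are semisimple and unitarisable, with the classical characters and branching rules.

"Dominant" always means dominant for $\mathfrak g$. For dominant $\lambda$, let $V_\lambda$ be the simple $U$-module. Its part of top degree is $W_\lambda$.

We use the following published results.

**(S1)** [HK1, HK3, Zw]. Put $\mathrm{ad}(l)x=l_{(1)}xS(l_{(2)})$ and
$$\mathfrak u=\mathrm{ad}(L)E_t\cong W_\theta,\qquad \mathfrak u^-=\{x^*:x\in\mathfrak u\}=\mathrm{ad}(L)E_t^*.$$
These spaces generate graded subalgebras $R=\bigoplus R_j$ and $R^-=\bigoplus R^-_j$. Multiplication $R^-\otimes R\otimes L\to U$ is bijective.

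**(S2)** [Zw; KT, §§3–4]. Let $\Lambda^0=\mathbb C$, $\Lambda^1=\mathfrak u$, $\Lambda^2=\ker(\mathfrak u\otimes\mathfrak u\to R)$, and
$$\Lambda^k=\bigcap_i\mathfrak u^{\otimes i}\otimes\Lambda^2\otimes\mathfrak u^{\otimes(k-i-2)}.$$
The algebra $R$ is Koszul. That is, $R\otimes\Lambda^\bullet$ with the differential $a\otimes x\otimes\xi\mapsto ax\otimes\xi$ is a resolution of $\mathbb C$.

The module $\Lambda^k$ has the character of the classical $k$-th exterior power. The dual algebra is Frobenius: a nonzero $\mathrm{vol}\in\Lambda^N$ is a nondegenerate tensor in $\Lambda^k\otimes\Lambda^{N-k}$ for each $k$.

**(S3)** [Dr; KS]. The element $Z_V$ is the quantum trace of a product of two triangular matrices over $U$. They are obtained by evaluating one leg of the universal R-matrix in $V$ or its dual, according to convention. The entry joining weights $\nu,\nu'$ is a homogeneous polynomial of weight $\pm(\nu-\nu')$ times a Cartan factor $K_{\pm\nu}$. The polynomials are in the $E_i$ for one matrix and in the $F_i$ for the other.

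**(S4)** [KS, NT]. Let $A$ be the Hopf $*$-algebra of matrix coefficients of $U$. It has commuting actions $x\triangleright a=a_{(1)}a_{(2)}(x)$ and $a\triangleleft x=a_{(1)}(x)a_{(2)}$, and $x\triangleright a^*=(S(x)^*\triangleright a)^*$.

Let $h$ be the Haar state. With the inner product $h(a^*b)$, the module $(A,\triangleright)$ is unitary. It is an orthogonal sum of $\dim V_\lambda$ copies of each $V_\lambda$. Moreover,
$$h(ab)=h\big(b\,(K_{-2\rho}\triangleright a\triangleleft K_{-2\rho})\big).$$
The universal and reduced C\*-completions of $A$ agree. We denote them by $\overline A$, and $h$ is faithful on $\overline A$.

The quantum flag manifold is $B=\{b\in A: l\triangleright b=\varepsilon(l)b\text{ for all }l\in L\}$.

### 2.2. Bundles and metrics

For a finite-dimensional $L$-module $M$ and a $U$-module $Y$, put
$$\Gamma(M,Y)=\mathrm{Hom}_L(M,Y),\qquad \Gamma(M)=\Gamma(M,A).$$
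The space $\Gamma(M)$ is a $B$-bimodule. A *bundle map* is precomposition with an $L$-linear map.

The module $M$ embeds in a finite-dimensional $U$-module. Taking matrix coefficients shows that
$$\text{the functionals }\varepsilon\circ f,\ f\in\Gamma(M),\text{ span }M^*.\tag{1}$$

A *metric* on $M$ is an invariant inner product. If $(e_j)$ is an orthonormal basis, we call $\eta_j=K_\rho e_j$ a *frame*. For unitary $Y$ we give $\mathrm{Hom}(M,Y)$ the inner product
$$\langle f,g\rangle=\sum_j\langle f(\eta_j),g(\eta_j)\rangle .$$
Write $l\eta_j=\sum_i l_{ij}\eta_i$. Invariance of the metric says that
$$\overline{l_{ij}}=(S^{-2}(l^*))_{ji}.\tag{2}$$
For $f,g\in\Gamma(M)$ put $(f|g)=\sum_jf(\eta_j)^*g(\eta_j)$. By (2),
$$l\triangleright(f|g)=\sum_{i,k}\big(l_{(2)}S^{-1}(l_{(1)})\big)_{ki}\,f(\eta_i)^*g(\eta_k)=\varepsilon(l)(f|g).$$
So $(\cdot|\cdot)$ is a covariant $B$-valued Hermitian metric, and $\langle f,g\rangle=h((f|g))$.

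Schur's lemma gives
$$\Gamma(M,Y)=\bigoplus_\nu\Gamma(W_\nu,Y)\otimes\mathrm{Hom}_L(M,W_\nu).\tag{3}$$
Choosing a metric on $M$ amounts to choosing an arbitrary inner product on each space $\mathrm{Hom}_L(M,W_\nu)$. Bundle maps act on these second factors.

### 2.3. The Dolbeault complex

Put $M_k=\Lambda^k\otimes W$, so that $M_{k+1}\subset\mathfrak u\otimes M_k$. Define
$$\Omega^k(Y)=\Gamma(M_k,Y),\qquad (df)(x\otimes m)=x\cdot f(m).$$
The map $df$ is $L$-linear because the action map $\mathfrak u\otimes Y\to Y$ is. The definition of $\Lambda^2$ gives $d^2=0$.

Write $\Omega^k=\Omega^k_W=\Omega^k(A)$. By (S4), $\Omega=\bigoplus_k\Omega^k$ is the orthogonal sum of finite-dimensional subcomplexes $H_\lambda$, each consisting of $\dim V_\lambda$ copies of $\Omega(V_\lambda)$. Hence $D=d+d^*$ is essentially self-adjoint on $\Omega$. It commutes with the coaction $f\mapsto\Delta\circ f$.

Let $\mathbb C_\chi$ be a one-dimensional $L$-module. For $j\ne t$ we have $\chi(E_j)=\chi(F_j)=0$ and $\chi(K_j)=1$. So $\chi$ is central for convolution, and the flip $M\otimes\mathbb C_\chi\to\mathbb C_\chi\otimes M$ is $L$-linear. For $f\in\Omega^k_{\mathbb C_\chi}$ and $g\in\Omega^m_W$, define $f\wedge g\in\Omega^{k+m}_{\mathbb C_\chi\otimes W}$ by
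$$(f\wedge g)(\xi\otimes\eta)=f(\xi)g(\eta).$$

**Lemma 1.** $d(f\wedge g)=df\wedge g+(-1)^k\chi(K_t)\,f\wedge dg$.

*Proof.* We have
$$\Delta(\mathrm{ad}(l)E_t)=\mathrm{ad}(l)E_t\otimes1+l_{(1)}K_tS(l_{(3)})\otimes\mathrm{ad}(l_{(2)})E_t .$$
Thus $\Delta x=x\otimes1+x_{(-1)}\otimes x_{(0)}$ for $x\in\mathfrak u$, where the second term is a coaction of $L$. Centrality of $\chi$ gives $\chi(x_{(-1)})x_{(0)}=\chi(K_t)x$.

Let $\sum x\otimes y\in\Lambda^2$. The component of bidegree $(1,1)$ of $\Delta(\sum xy)=0$ is
$$\sum\big(xy_{(-1)}\otimes y_{(0)}+x_{(-1)}y\otimes x_{(0)}\big)=0.$$
Apply the map $\mathfrak uL\to\mathfrak u$, $xl\mapsto\varepsilon(l)x$, to the first leg. We find that $x\otimes y\mapsto\mathrm{ad}(x_{(-1)})y\otimes x_{(0)}$ equals $-1$ on $\Lambda^2$. Iterating, the map $x\otimes\xi\mapsto x_{(-1)}\xi\otimes x_{(0)}$ equals $(-1)^k$ on $\Lambda^{k+1}$. The lemma now follows from
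$$x\triangleright\big(f(\xi)g(\eta)\big)=(x\triangleright f(\xi))\,g(\eta)+\chi(K_t)\,f(x_{(-1)}\xi)\,(x_{(0)}\triangleright g(\eta)).\qquad\square$$

In particular, $d(bf)=db\wedge f+b\,df$ for $b\in B$.

**Lemma 2.** *The functionals $\varepsilon\circ(db\wedge f)$, with $b\in B$ and $f\in\Omega^k$, span $M_{k+1}^*$. Every degree-preserving bundle map of $\Omega$ which commutes with $d$ is a scalar.*

*Proof.* Take a nonzero $L$-invariant vector $v\in V_\theta$. It is not a highest weight vector, so the $L$-map $\mathfrak u\to V_\theta$, $x\mapsto xv$, is nonzero and hence injective. The matrix coefficients $b=\phi(\,\cdot\,v)$, for $\phi\in V_\theta^*$, lie in $B$. The corresponding functionals $\varepsilon\circ db$ therefore span the dual of $\mathfrak u$. With (1), this proves the first claim.

A bundle map is scalar on $\Omega^0$ by Schur's lemma. Subtract this scalar. If the resulting map vanishes on $\Omega^k$, then it kills all forms $db\wedge f=d(bf)-b\,df$. By the first claim it vanishes on $\Omega^{k+1}$. $\square$

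This Koszul description of the Dolbeault complex is that of [KT]; see also [HK3]. Here is the identification with the Heckenberger–Kolb calculus in our conventions.

By Lemmas 1 and 2 and Takeuchi's equivalence, $\Omega_{\mathbb C}$ is a differential calculus generated by $B$. Its first-order part is covariant and irreducible, so it is one of the two calculi of [HK1]. The maximal prolongation of that calculus has ranks $\binom Nk$ by [HK2], so it equals $\Omega_{\mathbb C}$.

The operator $d$ on $\Gamma(W)$ is its unique covariant $\bar\partial$-connection, since $\mathrm{Hom}_L(\mathfrak u\otimes W,W)=0$. Finally, the isomorphism $U_q\cong U_{q^{-1}}$ fixing the $K_\nu$ exchanges $\mathfrak u$ and $\mathfrak u^-$. As we allow all $q\ne1$, both complex structures are covered.

### 2.4. Differential operators

Let $U_{\le m}$ be the span of all products of elements of $L$ and at most $m$ factors $E_t$ or $F_t$. Reordering a product into triangular form does not increase the number of these factors. Also $L\mathfrak u=\mathfrak uL$ and $L\mathfrak u^-=\mathfrak u^-L$. Hence $U_{\le m}=\bigoplus_{i+j\le m}R_i^-R_jL$.

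Put
$$I(M)=U\otimes_LM,\qquad I_m(M)=U_{\le m}\otimes_LM=\bigoplus_{i+j\le m}R^-_i\otimes R_j\otimes M .$$
Each $I_m(M)$ is a finite-dimensional $L$-module. Every $f\in\Gamma(M,Y)$ extends uniquely to a $U$-map $\tilde f:I(M)\to Y$.

A *differential operator of order at most $m$* is specified by an $L$-map $\widehat T:M'\to I_m(M)$. It acts by
$$T:\Gamma(M,Y)\to\Gamma(M',Y),\qquad Tf=\tilde f\circ\widehat T .$$
Operators are composed by composing the associated $U$-maps $I(M')\to I(M)$. Bundle maps have order zero, and $d$ has order one.

**Lemma 3.** *There is an $L$-map $\widehat{d^*}:M_k\to\mathfrak u^-\otimes M_{k+1}$ which gives the adjoint of $d$ for every unitary $Y$. It is unchanged if all the $M_k$ are tensored with $\mathbb C_\chi$ and keep their metrics.*

*Proof.* Write $df=\sum_a x_a\circ f\circ P_a$, with $x_a\in\mathfrak u$ and linear maps $P_a:M_{k+1}\to M_k$. Then
$$d^*g=\mathrm{pr}\Big(\sum_a x_a^*\circ g\circ P_a^\dagger\Big).$$
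Here $\dagger$ is the adjoint for which the frames are orthonormal, and $\mathrm{pr}$ is the orthogonal projection of $\mathrm{Hom}$ onto $\mathrm{Hom}_L$.

The adjoint of an $L$-map between finite-dimensional unitary $L$-modules is an $L$-map. So $\mathrm{pr}$ commutes with postcomposition by such maps. Apply this to $\tilde g$ on $\mathfrak u^-\otimes M_{k+1}$, with any invariant inner product on that module. We may then take
$$\widehat{d^*}=\mathrm{pr}\Big(m\mapsto\sum_a x_a^*\otimes P_a^\dagger m\Big).$$
Twisting by $\chi$ rescales all frames by one common factor and leaves $\mathrm{Hom}_L$ unchanged. This gives the last claim. $\square$

## 3. Proof of Theorem A

Put $\tau_\lambda=Q^{(\lambda,\theta)/2}$. All constants in this section are independent of $\lambda$.

**Lemma 4.** *An operator of order at most $m$ has norm $O(\tau_\lambda^m)$ on $\Gamma(M,V_\lambda)$.*

*Proof.* Decompose $V_\lambda$ orthogonally under $E_t,F_t,K_t^{\pm1}$. A summand of dimension $n+1$ satisfies
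$$n\le\max_w(w\lambda,\alpha_t)\le(\lambda,\theta),$$
where $w$ runs over the Weyl group. On a vector of this summand with $K_t$-eigenvalue $q^a$,
$$E_t^*E_t=q^a\Big[\frac{n-a}2\Big]\Big[\frac{n+a}2+1\Big],\qquad F_t^*F_t=q^{2-a}\Big[\frac{n+a}2\Big]\Big[\frac{n-a}2+1\Big].$$
Here $[j]=(q^j-q^{-j})/(q-q^{-1})\le Q^j/(Q-Q^{-1})$. Thus $E_t$ and $F_t$ have norm $O(\tau_\lambda)$ on any fixed weight space.

We show by induction on $m$ that $\|\tilde f(y)\|\le C_y\tau_\lambda^m\|f\|$ for each $y\in I_m(M)$. The case $m=0$ is clear.

The space $I_{m+1}(M)$ is spanned by $I_m(M)$ and by vectors $lE_ty$ and $lF_ty$, where $l\in L$ and $y\in I_m(M)$ is a weight vector. Applying $E_t$ or $F_t$ to $\tilde f(y)$ costs a factor $O(\tau_\lambda)$. Applying $l$ costs a bounded factor, because $\tilde f(I_{m+1}(M))$ is a unitary $L$-module whose simple constituents belong to a fixed finite list.

This completes the induction. Now apply the estimate to the images under $\widehat T$ of a frame. $\square$

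**Proposition 5.** *Let $V$ be simple of depth $r\ge1$. There are differential operators $s:\Omega^{k+1}\to\Omega^k$ of order at most $2r-1$ such that*
$$ds+sd=Z_V-z_V(\mu).$$
*The identity holds already for the associated maps of induced modules.*

*Proof.* By (S3), the entries of both matrices defining $Z_V$ lie in $U_{\le r}$. Hence $z:=Z_V-z_V(\mu)$ lies in $U_{\le2r}$.

Let $\delta:I(M_{k+1})\to I(M_k)$ be the $U$-map associated with $d$. Under the identification
$$I(M_k)=R^-\otimes(R\otimes\Lambda^k)\otimes W,$$
it is the Koszul differential on the middle factor. By (S2), this complex is exact in positive degrees. Its cokernel in degree zero is the generalised Verma module $R^-\otimes W$. This is a highest weight module of highest weight $\mu$, so $z$ annihilates it.

The map $\delta$ preserves the $R^-$-degree and raises the $R$-degree by exactly one. Therefore
$$I_{2r}(M_k)\cap\operatorname{im}\delta=\delta\big(I_{2r-1}(M_{k+1})\big).\tag{4}$$

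Set $\sigma_{-1}=0$. We construct $U$-maps $\sigma_k:I(M_k)\to I(M_{k+1})$ such that
$$\sigma_k(M_k)\subset I_{2r-1}(M_{k+1}),\qquad \delta\sigma_k+\sigma_{k-1}\delta=z .$$
Given the earlier maps, put $\varphi=z-\sigma_{k-1}\delta$. This map is $U$-linear because $z$ is central, and $\varphi(M_k)\subset I_{2r}(M_k)$.

Its image lies in $\operatorname{im}\delta$. For $k=0$ this holds because $z$ kills the cokernel. For $k>0$ it follows from exactness and
$$\delta\varphi=z\delta-(z-\sigma_{k-2}\delta)\delta=0 .$$
By (4) and semisimplicity, $\varphi|_{M_k}$ lifts through $\delta$ to an $L$-map $M_k\to I_{2r-1}(M_{k+1})$. Let $\sigma_k$ be its $U$-linear extension. The operators $s$ with $\widehat s=\sigma_k|_{M_k}$ have the required properties. $\square$

We also need the following inequality. Suppose that $\lambda\neq\mu$ are dominant and that $\lambda-\mu$ is a nonnegative combination of simple roots. Then, for nontrivial $V$,
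$$z_V(\lambda)>z_V(\mu).\tag{5}$$
Indeed, $x\mapsto\sum_\nu\dim V[\nu]\,q^{2(x,\nu)}$ is strictly convex and Weyl invariant. The point $\mu+\rho$ lies in the convex hull of the Weyl orbit of $\lambda+\rho$ and is not a vertex.

**The eigenvalue bounds.** The upper bound is Lemma 4 applied to $d$.

For the lower bound take $V=V_\theta$, which has depth two. Both $\theta$ and $-\theta$ are weights of $V$, so
$$z_V(\lambda)\ge Q^{2(\lambda+\rho,\theta)}\ge\tau_\lambda^4 .$$
By Proposition 5 and Lemma 4, $\|s\|\le C\tau_\lambda^3$ on $\Omega(V_\lambda)$. For $f$ in this space,
$$(z_V(\lambda)-z_V(\mu))\|f\|^2=\langle d^*f,sf\rangle+\langle s^*f,df\rangle\le C\tau_\lambda^3\|f\|\big(\|d^*f\|+\|df\|\big).$$
Since $d^2=0$, we have $\|Df\|^2=\|df\|^2+\|d^*f\|^2$. Hence
$$\|Df\|\ge\frac{\tau_\lambda}{2\sqrt2\,C}\,\|f\|\qquad\text{whenever }\tau_\lambda^4\ge2z_V(\mu).$$
Only finitely many dominant $\lambda$ have $(\lambda,\theta)$ below a given bound. This proves the lower bound and compactness of the resolvent.

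**The remaining axioms.** Left multiplication by $A$ is bounded on $L^2(A,h)$, so $\overline B$ acts on $H$ by a $*$-representation. For $b\in B$,
$$([d,b]f)(x\otimes m)=(x\triangleright b)f(m).$$
Thus $[d,b]$ is bounded, and so is $[d^*,b]=-[d,b^*]^*$.

The representation of $\overline B$ is faithful already on $\overline{\Omega^0}$. To see this, fix $0\ne w\in W$. The elements $f(w)$, for $f\in\Omega^0$, form a left coideal of $A$ on which $\varepsilon\neq0$. Since $a_{(2)}S^{-1}(a_{(1)})=\varepsilon(a)1$, they generate $A$ as a right ideal. If $b\in\overline B$ kills $\Omega^0$, then $bf(w)=0$ by faithfulness of $h$. Hence $b=0$.

**The kernel.** Let $W$ be trivial. By Proposition 5 and (5), the complex $\Omega(V_\lambda)$ is exact for $\lambda\ne0$, so $D$ is invertible on it. For reasons of degree, $\Omega(V_0)=\mathbb C$, concentrated in degree zero. Thus $\ker D=\mathbb C1$ and the index is $1$.

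**The Weyl law.** For an $L$-module $M$ put
$$a_M(k)=\sum_{(\lambda,\theta)\le2k}\dim V_\lambda\cdot\dim\Gamma(M,V_\lambda).$$
Take $M=\bigoplus_jM_j$, which has dimension $2^N\dim W$. The eigenvalue bounds give a constant $k_0$ such that, for large $k$,
$$a_M(k-k_0)\le n(Q^k)\le a_M(k+k_0).$$
The function $a_M$ does not depend on $q$, so we compute it classically.

By the tensor product formula of [PRV], the multiplicity of $V_\lambda$ in $\mathrm{End}\,V_{k\omega_t}$ is the dimension of
$$\{v\in V_\lambda[0]: E_jv=0\ (j\ne t),\ E_t^{k+1}v=0\}.$$
The conditions with $j\ne t$ say that $v$ is Levi invariant. If $(\lambda,\theta)\le2k$, the last condition is automatic. If $(\lambda,\theta)>2k$, then $V_\lambda$ does not occur in $\mathrm{End}\,V_{k\omega_t}$, because $(\omega_t,\theta)=1$. By the Borel–Weil theorem,
$$a_{\mathbb C}(k)=(\dim V_{k\omega_t})^2\sim(\deg X/N!)^2k^{2N}.$$

Let $B_1$ be the classical limit of $B$, the coordinate ring of an irreducible affine variety. Choose $\dim M$ sections of the classical bundle which are independent at one point, and do the same for the dual bundle. These sections give injections
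$$B_1^{\dim M}\longrightarrow\Gamma(M)\longrightarrow B_1^{\dim M}.$$
Every constituent $V_\nu$ of $V_\lambda\otimes V_{\lambda'}$ has $(\nu,\theta)\le(\lambda+\lambda',\theta)$. So both injections raise the filtration by $(\lambda,\theta)$ by a bounded amount. It follows that $a_M(k)\sim\dim M\cdot a_{\mathbb C}(k)$. This completes the proof of Theorem A. $\blacksquare$

## 4. Proof of Theorem B

Let $V$ have depth one. Put
$$Z=\frac{Z_V}{(q-q^{-1})^{2}},\qquad \zeta(\lambda)=\frac{z_V(\lambda)-z_V(\mu)}{(q-q^{-1})^{2}}.$$
After rescaling, Proposition 5 gives an operator $s$ of order one with $ds+sd=\zeta(\lambda)$ on $\Omega(V_\lambda)$. For dominant $\mu$ we choose the metrics so that $s=d^*$. The general case follows by twisting.

**Step 1: $\mu$ is dominant.** The module $M_k$ embeds in $\mathfrak u^{\otimes k}\otimes W_\mu$, which is the top-degree part of $V_\theta^{\otimes k}\otimes V_\mu$. So every highest weight $\lambda$ of $M_k$ is dominant. If $k\ge1$, then $\lambda-\mu$ is a nonempty sum of positive roots, and (5) gives $\zeta(\lambda)>0$.

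Choose any metric on $M_0$. Suppose that metrics on $M_0,\dots,M_k$ have been chosen so that $s=d^*$ in degrees at most $k$. Then $sd=\zeta(\lambda)-dd^*$ is self-adjoint on every $\Omega^k(V_\lambda)$.

Let $\lambda$ be a highest weight of $M_{k+1}$. Comparing degrees gives
$$\Omega^{k+2}(V_\lambda)=0,\qquad \Omega^{k+1}(V_\lambda)=\mathrm{Hom}_L(M_{k+1},W_\lambda).$$
On the second space $ds=\zeta(\lambda)>0$, so $s$ is injective there. Define an inner product on it by
$$\langle g,g'\rangle=\zeta(\lambda)^{-1}\langle sg,sg'\rangle .$$
By (3), these inner products determine a metric on $M_{k+1}$. For $f\in\Omega^k(V_\lambda)$,
$$\langle g,df\rangle=\zeta(\lambda)^{-1}\langle sg,sdf\rangle=\zeta(\lambda)^{-1}\langle sdsg,f\rangle=\langle sg,f\rangle .$$
Thus $T=s-d^*$ vanishes on $\Omega^{k+1}(V_\lambda)$ for these finitely many $\lambda$.

We claim that this forces $\widehat T=0$. By order and degree, $\widehat T$ maps $M_k$ into $\mathfrak u^-\otimes M_{k+1}$. Decompose $M_{k+1}$ into simple modules. For a summand $W_\lambda$, apply $Tg=0$ to the projection $g:M_{k+1}\to W_\lambda\subset V_\lambda$. The corresponding component of $\widehat T$ then takes values in
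$$\ker(\mathfrak u^-\otimes W_\lambda\to V_\lambda).\tag{6}$$

The kernel of the map from the generalised Verma module $R^-\otimes W_\lambda$ onto $V_\lambda$ is generated by the singular vector $F_t^{(\lambda,\alpha_t)+1}w_\lambda$. So the space (6) is zero unless $(\lambda,\alpha_t)=0$. In that case it is $W_{\lambda-\alpha_t}$, whose highest weight is not dominant. All highest weights of $M_k$ are dominant, so $\widehat T=0$.

This completes the induction. Since $\widehat s=\widehat{d^*}$, the formula of Theorem B holds for the associated maps of induced modules.

For uniqueness, suppose that the formula holds for some metrics, and let $\lambda$ be a highest weight of $M_{k+1}$. Then $dd^*=\zeta(\lambda)$ on $\Omega^{k+1}(V_\lambda)$, so
$$\|g\|^2=\zeta(\lambda)\min\{\|f\|^2:df=g\}.$$
Hence the metric on $M_k$ determines the metric on $M_{k+1}$. The metric on the simple module $M_0$ is unique up to a factor.

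**Step 2: $\mu$ is arbitrary.** Write $W=W'\otimes\mathbb C_\chi$, where $W'$ has dominant highest weight and the weight of $\chi$ is a multiple of $\omega_t$. Use the metrics found for $W'$.

If $T$ is an operator of order at most two on $\Omega^k$, then by degree $\widehat T$ takes values in
$$M_k\oplus(\mathfrak u^-\otimes\mathfrak u\otimes M_k).$$
Call its second component the *symbol* of $T$. We compare the symbols for $W$ and $W'$.

First, we have the inclusion (compare [M2])
$$\mathfrak u\mathfrak u^-\subset\mathfrak u^-\mathfrak u+L.\tag{7}$$
Indeed, the right side is $\mathrm{ad}(L)$-stable and contains $E_tE_t^*$. The tensor $E_t\otimes E_t^*$ of a lowest and a highest weight vector generates $\mathfrak u\otimes\mathfrak u^-$. By (7) and Lemma 3, twisting does not change the symbol of $D^2$.

Next, let $L'$ be generated by the $E_j,F_j,K_j^{\pm1}$ with $j\ne t$. Twisting does not change the action of $L'$. The two matrices in (S3) are block triangular with two diagonal blocks, and the diagonal blocks have entries in $L$. Weights of $V$ of equal degree differ by integral combinations of the $\alpha_j$ with $j\ne t$. Together with (7), this gives
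$$Z\in\mathfrak u^-\mathfrak u\,L'K_\nu+L$$
for a single weight $\nu$. So twisting multiplies the symbol of $Z$ by $\chi(K_\nu)>0$.

Rescaling the metrics on the $M_k$ in geometric progression multiplies $d^*$, and hence $D^2$, by any desired positive number. We may therefore arrange that $D^2$ and $Z$ have the same symbol. Then $D^2-Z$ is a bundle map commuting with $d$, and Lemma 2 shows that it is a scalar.

On $M_0$ we have $\widehat{D^2}=\delta\circ\widehat{d^*}$. Passing to the cokernel of $\delta$, which has highest weight $\mu$, identifies the scalar as $-z_V(\mu)/(q-q^{-1})^2$. $\blacksquare$

## 5. Proof of Theorem C

Here $W=\mathbb C_\chi$ has weight $-\rho_{\mathfrak u}$. So $\mathrm{vol}$ is an invariant nondegenerate tensor in $M_k\otimes M_{N-k}$. Put
$$\kappa_k=(-1)^{k(k+1)/2}\chi(K_t)^{-k},\qquad \varsigma=(-1)^{N(N+1)/2}.$$

**Construction.** Start with arbitrary metrics. Let $(\eta_j)$ be a frame of $M_{N-k}$ and write $\mathrm{vol}=\sum_j\xi_j\otimes\eta_j$. Then $(\xi_j)$ is a basis of $M_k$. For $f\in\Omega^k$ define a linear map $\mathcal Jf:M_{N-k}\to A$ by
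$$(\mathcal Jf)(\eta_j)=\kappa_k\,f(\xi_j)^* .$$
Invariance of $\mathrm{vol}$ gives $S(l)\xi_i=\sum_jl_{ij}\xi_j$. Since $S(l)^*=S(S^{-2}(l^*))$, equation (2) gives $S(l)^*\xi_j=\sum_i\overline{l_{ij}}\,\xi_i$. This says that $\mathcal Jf$ is $L$-linear.

Thus $\mathcal J:\Omega^k\to\Omega^{N-k}$ is an antilinear bijection, and
$$\mathcal J(afb)=b^*(\mathcal Jf)a^*\qquad(a,b\in B).$$
Its square is precomposition with a linear map of $M_k$. That map is $L$-linear by (1), so $\mathcal J^2$ is a bundle map.

Let $\vartheta(a)=a\triangleleft K_\rho$. This automorphism preserves $h$ and $B$, commutes with $\triangleright$, and satisfies $\vartheta(a)^*=\vartheta^{-1}(a^*)$. It acts on $\Omega$ and commutes with $d$ and $d^*$.

Put $J=\mathcal J\vartheta$, so that $J^2=\mathcal J^2$. The bilinear form $\beta(f,g)=\langle Jf,g\rangle$ is nondegenerate. For $f\in\Omega^k$ and $g\in\Omega^{N-k}$ it equals
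$$\beta(f,g)=\kappa_k\,h\big((\vartheta f\wedge g)(\mathrm{vol})\big).$$
In particular, $\beta$ does not depend on the metrics.

We have $h(x\triangleright a)=0$ for $x\in\mathfrak u$, so $h((d\omega)(\mathrm{vol}))=0$ for all $\omega\in\Omega^{N-1}_{W\otimes W}$. Lemma 1 and the choice of $\kappa_k$ now give
$$\beta(df,g)=\beta(f,dg).\tag{8}$$

**Symmetry of $\beta$.** By (S4), $h(\vartheta(a)b)=h(\vartheta(b)(K_{-2\rho}\triangleright a))$. Hence
$$\beta(f,g)=\kappa_k\sum_jh\big(\vartheta(g(\eta_j))\,f(K_{-2\rho}\xi_j)\big).$$
The functional $\eta\otimes\xi\mapsto h(\vartheta(g(\eta))f(\xi))$ is $L$-invariant. We may therefore replace $\sum_j\eta_j\otimes K_{-2\rho}\xi_j$ by its invariant component.

By nondegeneracy, every invariant tensor in $M_{N-k}\otimes M_k$ is obtained from $\mathrm{vol}$ by an $L$-endomorphism of $M_k$. So there is a bundle map $\Theta$ with
$$\beta(f,g)=\beta(g,\Theta f).$$
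In degree zero, $\Theta$ is the scalar $\chi(K_{-2\rho})\kappa_0/\kappa_N$, whose sign is $\varsigma$. By (8),
$$\beta(g,\Theta df)=\beta(df,g)=\beta(f,dg)=\beta(dg,\Theta f)=\beta(g,d\Theta f).$$
So $\Theta$ commutes with $d$, and by Lemma 2 it is a scalar. Its definition then gives $\Theta^2=1$. Hence $\Theta=\varsigma$.

**Choice of metrics.** Put $T=\varsigma J^2$. The symmetry of $\beta$ gives
$$\langle Jg,Jf\rangle=\beta(g,Jf)=\varsigma\beta(Jf,g)=\langle Tf,g\rangle.\tag{9}$$
So $T$ is a positive invertible bundle map commuting with $J$.

By (3), the form $\langle T^{1/2}f,g\rangle$ is the inner product of another family of metrics. Pass to those metrics. Since $\beta$ is unchanged, $J$ is replaced by $T^{-1/2}J$, whose square is $\varsigma$. Equation (9) for the new metrics shows that the new $J$ is antiunitary.

**The axioms.** Equation (8) says that $Jd=d^*J$. Since $J^2=\varsigma$, we also get $Jd^*=dJ$. Hence $JD=DJ$. The relation with $\gamma$ follows from $J\Omega^k=\Omega^{N-k}$.

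For $b\in B$, the operator $JbJ^{-1}$ is right multiplication by $\vartheta(b)^*$. It commutes with $a$ and $[d,a]$, which are matrices of left multiplications. The set $JBJ^{-1}$ is closed under adjoints, so it also commutes with $[d^*,a]=-[d,a^*]^*$. $\blacksquare$

**Remark.** The operator $\mathcal J=J\vartheta^{-1}$ satisfies the same algebraic axioms on $\Omega$. It implements the geometric right action, $fb=\mathcal Jb^*\mathcal J^{-1}f$, and
$$\langle\mathcal Jf,\mathcal Jg\rangle=\langle\vartheta^{-2}g,f\rangle .$$
This extends the twisted isometry found by Beggs and Majid on the $q$-sphere [BM, §3.2] to all spin irreducible quantum flag manifolds.

## 6. Proof of Theorem D

We prove a stronger compactness statement on the full quantum flag manifold
$$\mathcal F=\{a\in A:K_\nu\triangleright a=a\text{ for all }\nu\}\supset B.$$
Put $\ell(a)=\max_i\|E_i\triangleright a\|$. Norms of elements of $A$ are now C\*-norms.

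**Proposition 6.** *The set $\mathcal B=\{a\in\mathcal F:h(a)=0,\ \ell(a)\le1\}$ is totally bounded.*

We approximate the identity by convolution with states close to the counit, as in [AKK, MK]. The rank-one estimate is of the kind used in [AK]. We pass to higher rank by multiplying rank-one states along a reduced word for the longest Weyl group element.

*Proof.* **Rank one.** Fix $i$ and put $p=\min(q_i,q_i^{-1})$. Restriction to the subalgebra generated by $E_i,F_i,K_i^{\pm1}$ gives a $*$-homomorphism $r_i:A\to\mathcal O(SU_p(2))$. In a suitable weight basis, the fundamental matrix of $SU_p(2)$ and its standard representation on $\ell^2(\mathbb N)$ are
$$\begin{pmatrix}\mathsf a&-p\mathsf c^*\\ \mathsf c&\mathsf a^*\end{pmatrix},\qquad \pi(\mathsf a)e_n=\sqrt{1-p^{2n}}\,e_{n-1},\qquad \pi(\mathsf c)e_n=p^ne_n .$$
Let $\phi_n$ be the vector state of $e_n$. We claim that for $f\in\mathcal O(SU_p(2))$ with $K_i\triangleright f=f$,
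$$|\phi_n(f)-\varepsilon(f)|\le Cp^n\|E_i\triangleright f\|.\tag{10}$$

Put $y=\mathsf c^*\mathsf c$. Such an $f$ is a linear combination of the elements $y^j(\mathsf a\mathsf c^*)^m$ and their adjoints. Averaging over left translations by the circle removes the terms with $m>0$. It preserves $\phi_n(f)$ and $\varepsilon(f)$, and does not increase $\|E_i\triangleright f\|$. So we may assume that $f=g(y)$ for a polynomial $g$.

On $K_i$-invariant elements, $E_i$ acts as a derivation. Therefore, for $m\neq n$,
$$\langle e_m,\pi(E_i\triangleright g(y))e_n\rangle=\frac{g(p^{2m})-g(p^{2n})}{p^{2m}-p^{2n}}\,\langle e_m,\pi(E_i\triangleright y)e_n\rangle .$$
The element $E_i\triangleright y$ is a nonzero multiple of $\mathsf{ac}$ or of its adjoint. Also
$$\langle e_n,\pi(\mathsf{ac})e_{n+1}\rangle=p^{n+1}\sqrt{1-p^{2n+2}}.$$
It follows that $|g(p^{2n})-g(p^{2n+2})|\le Cp^n\|E_i\triangleright f\|$. Since $\phi_n(f)=g(p^{2n})$ and $\varepsilon(f)=g(0)$, summing a geometric series proves (10).

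**Products of states.** Put $\phi_{i,n}=\phi_n\circ r_i$ and $\Phi_{i,n}=(\mathrm{id}\otimes\phi_{i,n})\Delta$. Each $\Phi_{i,n}$ is a contraction of $\overline A$.

For $a\in\mathcal F$, apply (10) to $(\omega\otimes r_i)\Delta a$, where $\omega$ is any functional on $\overline A$ of norm at most one. This gives
$$\|a-\Phi_{i,n}a\|\le Cp^n\ell(a).$$

Fix a reduced word $s_{i_1}\cdots s_{i_m}$ for the longest Weyl group element, and put
$$\Psi_n=\Phi_{i_1,n}\cdots\Phi_{i_m,n}=(\mathrm{id}\otimes\psi_n)\Delta,\qquad \psi_n=\phi_{i_1,n}*\cdots*\phi_{i_m,n}.$$
We have the telescoping identity
$$a-\Psi_na=\sum_j\Phi_{i_1,n}\cdots\Phi_{i_{j-1},n}(a-\Phi_{i_j,n}a).$$
Hence there are constants $\delta_n\to0$ with
$$\|a-\Psi_na\|\le\delta_n\,\ell(a)\qquad(a\in\mathcal F).\tag{11}$$

**Compactness of $\Psi_n$ on $\mathcal F$.** The state $\psi_n$ is the vector state of $e_n^{\otimes m}$ in the Soibelman representation $\pi_{w_0}=\pi r_{i_1}\otimes\cdots\otimes\pi r_{i_m}$. Reshetikhin and Yakimov [RY, §5] prove that
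$$h(a)=\int\mathrm{Tr}\big(\varrho\,(\pi_{w_0}\otimes\chi_u)(a)\big)\,du .$$
Here $u$ ranges over the maximal torus, $\chi_u$ is the corresponding character of $A$, and $\varrho$ is diagonal in the standard basis with strictly positive entries.

On $\mathcal F$ the integrand does not depend on $u$. Thus
$$|\psi_n(a)|^2\le\psi_n(a^*a)\le C_n\,h(a^*a)\qquad(a\in\mathcal F).$$
By the Riesz representation theorem, $\psi_n|_{\mathcal F}$ is a norm limit of functionals $h(x^*\,\cdot\,)$ with $x\in\mathcal F$. Since $\Delta\mathcal F\subset A\otimes\mathcal F$, the map $\Psi_n|_{\mathcal F}$ is a norm limit of the maps
$$G_x=(\mathrm{id}\otimes h(x^*\,\cdot\,))\Delta .$$
We have $G_x=G_x\Pi$, where $\Pi$ is the projection onto the finitely many Peter–Weyl components occurring in $x$. So $G_x$ has finite rank, and $\Psi_n|_{\mathcal F}$ is compact.

**Conclusion.** Choose $x$ with $\|\Psi_0-G_x\|\le\frac12$ on $\mathcal F$. For $a\in\mathcal B$, equation (11) gives
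$$\|a\|\le2\delta_0+2\|G_x\Pi a\|.$$
The projection $\Pi$ is bounded and commutes with the $E_i$, so $\ell(\Pi a)\le\|\Pi\|$. A vector of weight zero killed by all $E_i$ spans a trivial module. So $\ell$ is a norm on the finite-dimensional space $\Pi\mathcal F\cap\ker h$. It follows that $\mathcal B$ is bounded.

Each $\Psi_n(\mathcal B)$ is therefore totally bounded. By (11), so is $\mathcal B$. $\square$

*Proof of Theorem D.* Fix a metric on $\mathfrak u$. Let $b\in B$ and $f\in\Omega^0$. Then $[D,b]f=db\wedge f$. Since $M_1=\mathfrak u\otimes W$,
$$\|[D,b]f\|^2\ge c\,\langle f,(db|db)f\rangle ,$$
with $c>0$ independent of $b$ and $f$. The element $(db|db)$ lies in $B$, and $\overline B$ acts faithfully on $\overline{\Omega^0}$. Also $E_j\triangleright b=0$ for $j\ne t$. Hence
$$\ell(b)^2=\|E_t\triangleright b\|^2\le C\|(db|db)\|\le C'\|[D,b]\|^2 .$$
By Proposition 6, the set $\{b\in B:\|[D,b]\|\le1\}$ has totally bounded image in $\overline B/\mathbb C1$. This is Rieffel's criterion [Ri, Theorem 1.8] for the distance to induce the weak\* topology.

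It remains to compare the two choices of domain. The coaction on $\Omega$ defines a unitary $\mathcal U$ on $L^2(A,h)\otimes H$. It commutes with $1\otimes D$ and satisfies $\mathcal U(1\otimes b)\mathcal U^*=\Delta(b)$.

Let $b\in\overline B$ have bounded commutator with $D$. Let $\omega$ be a convex combination of vector states of $\overline A$ given by vectors in $A$. Then $b_\omega=(\omega\otimes\mathrm{id})\Delta(b)$ lies in $B$, and $\|[D,b_\omega]\|\le\|[D,b]\|$.

Such states are weak\* dense in the state space, because $\overline A$ acts faithfully on $L^2(A,h)$. As $\omega\to\varepsilon$, we have $b_\omega\to b$ in norm. So the two suprema agree. $\blacksquare$
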